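\documentclass[a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\title{Finiteness of twisted connected sum $G_{2}$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\re}{re}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbc}{\mathbb{C}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbq}{\mathbb{Q}}
\newcommand{\pone}{\mathbb{P}^{1}}
\newcommand{\calz}{\mathcal{Z}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\calu}{\mathcal{U}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\calq}{\mathcal{Q}}
\newcommand{\calm}{\mathcal{M}}
\newcommand{\ddbar}{i\partial\bar\partial}
\newcommand{\gtstr}{$G_{2}$\nobreakdash-\hspace{0pt}structure}
\newcommand{\gtmfd}{$G_{2}$\nobreakdash-\hspace{0pt}manifold}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
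\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that gluing asymptotically cylindrical \gtmfd s along a
cross-section $T^{2} \times K3$ produces only finitely many deformation
families of compact manifolds with holonomy $G_{2}$. In particular, the
twisted and extra-twisted connected sums, formed from all possible building
blocks and matchings, realise only finitely many diffeomorphism types.
We first show that building blocks are bounded together with their K\"ahler
classes, and then apply reduction theory and o-minimality to the matching
problem.
\end{abstract}

\maketitle

\section{Introduction}

Compact Riemannian $7$-manifolds with holonomy $G_{2}$ were first constructed
by Joyce \cite{joyce96}. They are Ricci-flat, and their deformations are
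unobstructed, but there is no general existence theorem for them. One of the
basic open questions is whether they fall into finitely many deformation
families. This is the counterpart of Yau's question about Calabi-Yau
$3$-folds, and a positive answer is expected on physical grounds (see Acharya
and Douglas \cite{ad}).

The great majority of the known examples are twisted connected sums. In this
construction, due to Kovalev \cite{kovalev03}, two asymptotically cylindrical
\gtmfd s with cross-section $T^{2} \times K3$ are joined along a long neck.
Each half is made from a circle and a K3-fibred algebraic $3$-fold, called a
building block. The supply of blocks was enlarged by Kovalev and Lee \cite{kl}
and by Corti, Haskins, Nordstr\"om and Pacini \cite{chnp}, and a recent search
by Braun, Heyes and Larfors \cite{bhl} found more than $500$ million matching
pairs. Dividing the halves by finite groups leads to the extra-twisted
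connected sums \cite{cgn, gn, jn3}, which have the same cross-section.
Nordstr\"om \cite{jn2} showed that the metrics obtained by gluing fill out a
neighbourhood of a boundary of the moduli space, whose points are represented
by matching pairs of halves. That description is local, and does not say how
many boundary components there are, either on one manifold or on all manifolds
together.

Our main result, theorem \ref{mainthm}, is that the total number with
cross-section $T^{2} \times K3$ is finite, up to diffeomorphism. Hence
\begin{quote}
\emph{only finitely many deformation families of compact manifolds with
holonomy $G_{2}$ can be obtained by gluing along $T^{2} \times K3$.}
\end{quote}
No assumption is made on the halves or on the way they are matched. The
finiteness question therefore has a positive answer for twisted and
extra-twisted connected sums, including those made from blocks that have not
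yet been found.

There are three places where an infinite family might have arisen. There might
be infinitely many blocks. A single block can have infinitely many marked
birational models, and a K\"ahler cone that is not polyhedral. Finally, the
halves are matched by an isometry of K3 surfaces, which is not holomorphic and
whose action on cohomology ranges over an infinite group. The finiteness
results that we know of avoid these difficulties by restricting the blocks,
for instance to those coming from Fano $3$-folds, where Crowley and
Nordstr\"om \cite{cn} enumerate matchings in low Picard rank.

For the first point we rely on the theorem of Chen, Di Cerbo, Han, Jiang and
Svaldi \cite{cdhjs} that rationally connected log Calabi-Yau $3$-folds are
bounded modulo flops. For the second we prove theorem \ref{blockthm}, which
bounds the blocks themselves and places all their K\"ahler classes in finitely
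many rational polyhedral cones. The idea of controlling flops by the cone
theorem for the generic fibre goes back to Kawamata \cite{kawamata97}, and was
developed by Li and Zhao \cite{lz}. It was used to prove boundedness of fibred
Calabi-Yau $3$-folds by Filipazzi, Hacon and Svaldi \cite{fhs} and by Engel,
Filipazzi, Greer, Mauri and Svaldi \cite{efgms}.

The control of K\"ahler classes is what lets us deal with the third point.
Combined with a theorem of Bakker, Klingler and Tsimerman \cite{bkt} on period
maps, it shows that the Hodge norms of the cross-sections of all halves lie in
finitely many Siegel sets. A matching preserves these norms, so it has only
finitely many possible actions on cohomology. For each of them the matching
condition defines a set in an o-minimal structure, and such a set has finitely
many components. Siegel sets and o-minimality were combined in a similar way
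by Bakker, Grimm, Schnell and Tsimerman \cite{bgst} to prove finiteness of
self-dual flux vacua.

The paper is organised as follows. Section \ref{setupsec} recalls the gluing
construction and states the results. In section \ref{halfsec} we describe the
halves by algebraic data, and in section \ref{blocksec} we prove that these
data are bounded. Section \ref{matchsec} treats the matching problem and
proves the main theorem. Section \ref{bdrysec} interprets it in terms of the
moduli space.

\section{Setup}
\label{setupsec}

\subsection{Preliminaries}

By a \emph{\gtmfd} we mean a connected $7$-manifold $M$ with a torsion-free
\gtstr{} $\varphi$. If $M$ is compact, then the holonomy is exactly $G_{2}$ if
and only if $\pi_{1}M$ is finite \cite[Proposition 10.2.2]{joyce00}. We write
$\calm$ for the moduli space of torsion-free \gtstr s on $M$. Two compact
\gtmfd s are \emph{deformation equivalent} if there is a diffeomorphism
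between them after which their \gtstr s lie in the same path component
of~$\calm$.

Suppose instead that $M$ has a single end, identified with
$\bbr^{+} \times X$ for a compact \emph{cross-section}~$X$. We call $\varphi$
\emph{EAC} (exponentially asymptotically cylindrical) if
\[ \varphi - (\Omega + dt \wedge \omega) \]
and all its derivatives are $O(e^{-\delta t})$ for some $\delta > 0$. Here
$(\Omega, \omega)$ is a Calabi-Yau structure on $X$, given by the real part of
a holomorphic volume form and a K\"ahler form. A family of such structures is
\emph{continuous} if the limits vary continuously in $C^{\infty}$, and the
remainders vary continuously in $C^{\infty}$ with weight $e^{\delta t}$, for a
locally uniform $\delta > 0$. A diffeomorphism is EAC if it is exponentially
asymptotic to a map $(t,x) \mapsto (t + c, \Xi(x))$. EAC Calabi-Yau $3$-folds
are defined in the same way.

We use the Torelli theorem for K3 surfaces in the following form (see
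\cite[Chapter VIII]{bhpv}). Given two hyper-K\"ahler K3 surfaces, an isometry
of their second integral cohomology lattices that identifies the three
K\"ahler classes is induced by a unique diffeomorphism that identifies the
three K\"ahler forms.

Now let $X$ be diffeomorphic to $T^{2} \times K3$. By the Cheeger-Gromoll
theorem its universal cover is $\bbr^{2} \times \Sigma$, where $\Sigma$ is a
hyper-K\"ahler K3 surface. The group $\Lambda = \pi_{1}X$ acts on $\bbr^{2}$ by
translations, because $b^{1}(X) = 2$. It acts trivially on $H^{2}(\Sigma)$, and
therefore on $\Sigma$. So $X = \bbr^{2}/\Lambda \times \Sigma$ is a Riemannian
product. In any oriented orthonormal coordinates $(u,v)$ on $\bbr^{2}$,
\begin{equation}
\label{crosseq}
\Omega = dv \wedge \omega^{I} + du \wedge \omega^{J}, \qquad
\omega = du \wedge dv + \omega^{K}
\end{equation}
for a hyper-K\"ahler triple $(\omega^{I}, \omega^{J}, \omega^{K})$ on $\Sigma$.

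\subsection{Gluing construction}

\begin{defn}
A \emph{matching pair} consists of EAC \gtmfd s $M_{\pm}$, with cross-sections
$(X_{\pm}, \Omega_{\pm}, \omega_{\pm})$, and a diffeomorphism
$r : X_{+} \to X_{-}$ such that
$r^{*}(\Omega_{-}, \omega_{-}) = (\Omega_{+}, -\omega_{+})$.
We call $r$ a \emph{matching}. \emph{Deformation equivalence} of matching pairs
is the relation generated by pulling back by EAC diffeomorphisms and by
continuous paths of triples $(\varphi_{+}, \varphi_{-}, r)$.
\end{defn}

Truncating $M_{\pm}$ at $t = L$ and identifying the boundaries by $r$ gives a
compact manifold $M$. For $L$ larger than some $L_{0}$, the construction of
\cite[\S 5]{kovalev03} defines a point $Y(\varphi_{+}, \varphi_{-}, L)$ of its
moduli space $\calm$. For fixed $r$, the threshold $L_{0}$ is an upper
semi-continuous function of $(\varphi_{+}, \varphi_{-})$, and $Y$ is continuous
\cite[\S 2]{jn2}. We say that these compact \gtmfd s are obtained by
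\emph{gluing along} $X_{+}$.

\begin{lem}
\label{gluelem}
Gluing deformation equivalent matching pairs gives deformation equivalent
compact \gtmfd s.
\end{lem}

\begin{proof}
Varying $L$ gives a path in $\calm$. Given a path of matching pairs, we can
make $r$ constant by extending the isotopy of cross-sections to $M_{-}$. Then
$L_{0}$ is bounded along the path, so $Y$ maps it to a path in $\calm$ for any
large $L$. An EAC diffeomorphism is isotopic, through EAC diffeomorphisms with
the same limit, to one that equals its limit far out on the end. Pulling back
by the latter commutes with gluing, up to a shift of $L$.
\end{proof}

\subsection{Statement of results}

\begin{thm}
\label{mainthm}
Up to deformation equivalence, there are only finitely many matching pairs of
EAC \gtmfd s whose cross-section is diffeomorphic to $T^{2} \times K3$ and
whose gluing has finite fundamental group.

Hence the compact manifolds with holonomy $G_{2}$ obtained by gluing along
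$T^{2} \times K3$ fall into finitely many deformation families, and have
finitely many diffeomorphism types.
\end{thm}

The second statement follows from the first by lemma \ref{gluelem}. The
algebraic input concerns the following class of varieties. We will see that
every half with cross-section $T^{2} \times K3$, apart from some quotients of
cylinders, is made from one of them.

\begin{defn}
A \emph{block} is a smooth projective rationally connected $3$-fold $Z$ such
that $|{-K_{Z}}|$ is a base point free pencil whose general member is a K3
surface.
\end{defn}

We write $Z \to \pone$ for the resulting fibration, and $\Sigma$ for a smooth
fibre or its class $-K_{Z}$. A block has no holomorphic forms of positive
degree. So $\Pic Z = H^{2}(Z;\bbz)$, and the K\"ahler classes are the ample real
classes. A \emph{family of blocks} is a smooth projective morphism
$\calz \to T$ to a smooth connected quasi-projective variety, all of whose
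fibres $\calz_{t}$ are blocks. A \emph{cone} for the family is a finite list of
line bundles $L_{1}, \ldots, L_{m}$ on $\calz$ that are nef, and whose sum is
ample, on every $\calz_{t}$. Then $\sum a_{j}L_{j}$ is a K\"ahler class on every
fibre whenever all $a_{j} > 0$.

\begin{thm}
\label{blockthm}
There are finitely many families of blocks, each equipped with a cone, with
the following property. For every block $Z$ and every K\"ahler class $\kappa$
on $Z$, there is an isomorphism from $Z$ to a fibre of one of the families
under which
\[ \kappa = a_{1}L_{1} + \cdots + a_{m}L_{m} + b\Sigma, \qquad
a_{j} > 0, \; b \in \bbr . \]
\end{thm}

The isomorphism depends on $\kappa$. The term $b\Sigma$ is harmless, since it
vanishes on $Z \setminus \Sigma$.

\section{The asymptotically cylindrical halves}
\label{halfsec}

\subsection{Splitting}

Let $\iota$ be a free involution of a Calabi-Yau $3$-fold $X$ with
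$\iota^{*}(\Omega, \omega) = (\Omega, -\omega)$. The quotient of $\bbr \times X$
by $(t,x) \mapsto (-t, \iota(x))$ is an EAC \gtmfd, which we call a
\emph{folded cylinder}. All other halves have the form used in the
extra-twisted connected sum construction.

\begin{lem}
\label{splitlem}
Let $M$ be an EAC \gtmfd{} with cross-section
$\bbr^{2}/\Lambda \times \Sigma$ that is not a folded cylinder. Then its
universal cover is $V \times \bbr$, with
$\varphi = dv \wedge \omega_{V} + \re \Omega_{V}$, where $V$ is a simply
connected EAC Calabi-Yau $3$-fold with holonomy $SU(3)$. For suitable
coordinates $(u,v)$ and some $\zeta > 0$, the cross-section of $V$ is
$\bbr/\zeta\bbz \times \Sigma$ and
\begin{equation}
\label{limiteq}
\omega_{V} \to dt \wedge du + \omega^{I}, \qquad
\Omega_{V} \to (du - i\,dt) \wedge (\omega^{J} + i\omega^{K}) .
\end{equation}
Moreover there are an automorphism $\gamma$ of $V$ of finite order $k$,
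asymptotic to $u \mapsto u + \zeta/k$, a number $\xi > 0$, and a lattice
$\bbz^{2} \subseteq \Lambda_{0} \subseteq \frac{1}{k}\bbz^{2}$, such that
$\Lambda = \{(\zeta x, \xi y) : (x,y) \in \Lambda_{0}\}$ and
\begin{equation}
\label{quoteq}
M = (V \times \bbr)/\Lambda_{0}, \qquad
(x,y) \cdot (z, v) = (\gamma^{kx}(z), v + \xi y) .
\end{equation}
\end{lem}

\begin{proof}
By \cite[Theorem A]{hhn}, $M$ has a finite normal cover $T^{j} \times V$, where
$V$ is simply connected, Ricci-flat and asymptotically cylindrical. If $V$ has
more than one end, then the cover is a product cylinder by the splitting
theorem. As $M$ has one end, it is then a folded cylinder. So $V$ has one end.

The cross-section of $T^{j} \times V$ is again of the form $T^{2} \times \Sigma$,
so $j \leq 2$. For an EAC \gtmfd{} with one end, the image of the first
cohomology in that of the cross-section is half-dimensional
\cite[Proposition 5.15]{jn1}, so $j \geq 1$. If $j = 2$ then the holonomy lies
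in $SU(2)$, so $V$ splits off a line and has two ends. Hence $j = 1$, and $V$
is a Calabi-Yau $3$-fold. If its holonomy were smaller than $SU(3)$ it would
split off $\bbr^{2}$, which contradicts linear volume growth.

The preimage in $V \times \bbr$ of the end of $M$ is connected, so
$\Lambda \to \pi_{1}M$ is onto. Its kernel has rank one, say $\bbz(\zeta, 0)$,
and the factor $\bbr$ is asymptotic to the orthogonal direction $\partial_{v}$.
This gives the cross-section of $V$, and \eqref{limiteq} follows from
\eqref{crosseq}. The deck transformations are asymptotic to translations of
$\bbr^{2}$, so they preserve $\partial_{v}$. Each is therefore the product of a
translation of $\bbr$ and an automorphism of $V$ asymptotic to a rotation in
$u$. These automorphisms form a finite group, since $M$ is finitely covered by
$T^{1} \times V$. An isometry of finite order that is asymptotic to the identity
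is trivial, so the group is cyclic, with a generator $\gamma$ as stated. The
kernel of its quotient map from $\Lambda$ has index $k$ and is of the form
$\zeta\bbz \oplus \xi\bbz$.
\end{proof}

\subsection{Compactification}

The next statement is the case of cross-section $S^{1} \times K3$ of the
compactification, existence and uniqueness theorems of Haskins, Hein and
Nordstr\"om.

\begin{thm}[{\cite[Theorems B--E]{hhn}}]
\label{hhnthm}
Let $Z$ be a smooth projective $3$-fold with a fibration over $\pone$ that has
a smooth K3 fibre $\Sigma \in |{-K_{Z}}|$, given locally by $w = 0$ for a
coordinate $w$ on $\pone$. Let $\kappa$ be a K\"ahler class, $\zeta > 0$, and
$\sigma \in H^{2,0}(\Sigma)$ with
$\sigma \cdot \bar\sigma = 2\kappa^{2} \cdot \Sigma$. Then
$V = Z \setminus \Sigma$ has a unique EAC Calabi-Yau structure such that
$\Omega_{V}$ has a simple pole along $\Sigma$, $[\omega_{V}] = \kappa|_{V}$, and
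\eqref{limiteq} holds with
\[ t + iu = -\tfrac{\zeta}{2\pi}\log w, \qquad
[\omega^{I}] = \kappa|_{\Sigma}, \qquad [\omega^{J} + i\omega^{K}] = \sigma . \]
Every simply connected irreducible EAC Calabi-Yau $3$-fold with cross-section
$S^{1} \times K3$ arises in this way.
\end{thm}

\begin{lem}
\label{rclem}
If $V$ is simply connected then $Z$ is a block.
\end{lem}

\begin{proof}
We have to show that $Z$ is rationally connected. It is simply connected, so
$H^{1}(\mathcal{O}_{Z}) = 0$ and $H^{2}(K_{Z}) = 0$. Also
$H^{3}(\mathcal{O}_{Z}) = H^{0}(K_{Z})^{*} = 0$. The sequence
$0 \to K_{Z} \to \mathcal{O}_{Z} \to \mathcal{O}_{\Sigma} \to 0$ then gives
\[ 0 \to H^{2}(\mathcal{O}_{Z}) \to H^{2}(\mathcal{O}_{\Sigma}) \to
H^{3}(K_{Z}) \to 0 , \]
so $H^{2}(\mathcal{O}_{Z}) = 0$. By Cao and H\"oring \cite{ch}, a simply
connected projective manifold with nef anticanonical bundle is the product of a
rationally connected manifold and one with trivial canonical bundle. The second
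factor is a point, since $Z$ has no holomorphic forms of positive degree.
\end{proof}

The automorphism $\gamma$ in lemma \ref{splitlem} extends continuously, and
hence holomorphically, to $Z$. The extension fixes $\Sigma$ pointwise and has
$\gamma^{*}dw = e^{-2\pi i/k}dw$ along $\Sigma$. By averaging we may take
$\kappa$ to be $\gamma$-invariant. Conversely, if $\gamma$ fixes $\Sigma$
pointwise and preserves $\kappa$, then it preserves the Calabi-Yau structure on
$V$ by uniqueness.

\subsection{Families of halves}

\begin{defn}
\label{admdef}
An \emph{admissible family} consists of a family of blocks $\calz \to S$ with a
cone $L_{1}, \ldots, L_{m}$, a positive integer $k$, a lattice
$\bbz^{2} \subseteq \Lambda_{0} \subseteq \frac{1}{k}\bbz^{2}$, and algebraic
families of smooth fibres $\Sigma_{s} \subset \calz_{s}$ and automorphisms
$\gamma_{s}$. We require that $\gamma_{s}$ has order $k$, fixes $\Sigma_{s}$
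pointwise and has $\gamma_{s}^{*}dw = e^{-2\pi i/k}dw$ there, and that the
action of $\Lambda_{0}/\bbz(1,0)$ in \eqref{quoteq} is free.

Its \emph{parameter space} $\calp$ is the set of $p = (s, a, \sigma, \zeta, \xi)$
such that $s \in S$, $\zeta, \xi > 0$, the class $\kappa = \sum a_{j}L_{j}$ has
all $a_{j} > 0$ and is $\gamma_{s}$-invariant, and
$\sigma \in H^{2,0}(\Sigma_{s})$ satisfies
$\sigma \cdot \bar\sigma = 2\kappa^{2} \cdot \Sigma_{s}$.
\end{defn}

Invariance of $\kappa$ is a linear condition on $a$ that is independent of $s$,
because $S$ is connected. So $\calp$ is a manifold. Theorem \ref{hhnthm} and
formula \eqref{quoteq} assign an EAC \gtmfd{} $(M_{p}, \varphi_{p})$ to each
$p \in \calp$. The following is a standard application of the implicit function
theorem; compare Conlon, Mazzeo and Rochon \cite{cmr}.

\begin{prop}
\label{contprop}
Near any $p_{0} \in \calp$, the $M_{p}$ can be identified with a fixed manifold
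with a cylindrical end so that $\varphi_{p}$ is a continuous family of EAC
\gtstr s.
\end{prop}

\begin{proof}
Choose $w$, depending on $s$, so that $\gamma_{s}$ acts on it linearly.
Trivialise $\calz$ smoothly and equivariantly near $p_{0}$, in such a way that
a neighbourhood of $\Sigma$ becomes $\{|w| < 1\} \times \Sigma$, with $\gamma$
acting on the first factor. Write $w = e^{-\tau - i\theta}$, and let
$\chi(\tau)$ be a cut-off function for the end. In these coordinates the
complex structures and the forms $\Omega_{V}$ converge exponentially to their
limits, smoothly in $p$. It remains to treat $\omega_{V}$.

The Ricci-flat K\"ahler form $\omega^{I}$ on $\Sigma$ depends smoothly on $p$.
Take closed real $(1,1)$-forms on $Z$ representing $\kappa$, depending smoothly
on $p$, and correct them by $\ddbar$ of a function so that they restrict to
$\omega^{I}$. Add $(\zeta/2\pi)^{2}\chi \, d\tau \wedge d\theta$, which is exact
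on $V$ and of type $(1,1)$. The resulting forms $\beta_{p}$ have the same class
and the same limit as $\omega_{V}$.

For small $\delta > 0$ the Laplacian of the metric at $p_{0}$ is an isomorphism
\[ B = C^{2,\alpha}_{\delta}(V) \oplus \bbr\chi\tau \;\longrightarrow\;
C^{0,\alpha}_{\delta}(V) , \]
where the subscript denotes decay like $e^{-\delta\tau}$. Indeed it is injective
on decaying functions, with image the functions of integral zero, and
$\int \Delta(\chi\tau) \neq 0$. So at $p_{0}$ there is $f_{0} \in B$ such that
$\omega_{V} - \beta_{p_{0}} - \ddbar f_{0}$ is primitive. A closed primitive
$(1,1)$-form is coclosed. This one is also decaying and exact, so it vanishes,
because the $L^{2}$ harmonic forms on $V$ inject into its cohomology (see
\cite[\S 5]{jn1}).

Since $\tau$ is pluriharmonic on the end for every $p$, the formula
\[ (p, f) \mapsto
\frac{(\beta_{p} + \ddbar f)^{3}}{\frac{3i}{4}\Omega_{V} \wedge
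\bar\Omega_{V}} - 1 \]
defines a smooth map to $C^{0,\alpha}_{\delta}(V)$ for $p$ near $p_{0}$ and
$f \in B$. It vanishes at $(p_{0}, f_{0})$, where its derivative in $f$ is a
non-zero multiple of the Laplacian. The implicit function theorem gives
solutions depending continuously on $p$, and elliptic regularity gives
continuity in the higher norms. By uniqueness they define the forms
$\omega_{V}$. Finally we use $v/\xi$ as coordinate on the factor $\bbr$ in
\eqref{quoteq}, and $t = \zeta\tau/2\pi$ as coordinate on the end. The latter
change preserves continuity after decreasing $\delta$.
\end{proof}

\section{Boundedness of blocks}
\label{blocksec}

A set of projective varieties is \emph{bounded} if its members are among the
fibres of a projective morphism of schemes of finite type. A birational map is
\emph{small} if it is an isomorphism in codimension one, and it is a
\emph{contraction} if its inverse contracts no divisor. A small map between
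blocks identifies the anticanonical pencils, so it commutes with the
fibrations. It is an isomorphism on the general fibre, since birational maps of
K3 surfaces are isomorphisms.

Being a block is a constructible condition in a projective family. By
stratifying the base, we can therefore include any bounded set of blocks in
finitely many families of blocks.

\subsection{Boundedness up to flops}

We need two theorems from birational geometry. Call a pair $(Z,B)$
\emph{$\epsilon$-lc} if its log discrepancies are at least $\epsilon$.

\begin{thm}[Chen, Di Cerbo, Han, Jiang and Svaldi \cite{cdhjs}]
\label{cdhjsthm}
Fix $\epsilon, \delta > 0$. There is a bounded set of normal projective
varieties with the following property. If $(Z,B)$ is a projective $\epsilon$-lc
pair of dimension $3$ with $K_{Z} + B \sim_{\bbq} 0$, $Z$ is rationally
connected, and $B$ is non-zero with coefficients at least $\delta$, then $Z$
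has a small birational map to a member of the set.
\end{thm}

\begin{thm}[Birkar {\cite[Theorem 1.2]{birkar}}, birational case]
\label{birkarthm}
Fix $\epsilon, d > 0$. The $3$-folds $Z$ that admit the following data form a
bounded set: a projective $\epsilon$-lc pair $(Z,B)$ with
$K_{Z} + B \sim_{\bbq} 0$, and a birational morphism to a normal projective
variety that has a very ample divisor of degree at most $d$.
\end{thm}

\begin{prop}
\label{flopprop}
There are finitely many families of blocks such that every block has a small
birational map to one of their fibres.
\end{prop}

\begin{proof}
Let $Z$ be a block, and let $B$ be half the sum of two distinct smooth fibres.
Then $(Z,B)$ is $\frac{1}{2}$-lc and $K_{Z} + B \sim_{\bbq} 0$. Theorem
\ref{cdhjsthm} gives a small map from $Z$ to a normal variety $Y$ with a very
ample divisor $A$ of bounded degree. Let $H$ be the strict transform on $Z$ of
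a general member of $|A|$. It is big, and $|H|$ has no fixed divisor.

Run the minimal model programme for $(Z, B + \eta H)$, with $\eta > 0$ small. An
extremal ray $R$ contracted in the first step has $H \cdot R < 0$, so its
contraction is small. We have $K_{Z} \cdot R \leq 0$, because $-K_{Z}$ is nef. A
smooth $3$-fold has no small $K$-negative extremal contraction \cite{mori}, so
$K_{Z} \cdot R = 0$. The step is thus a flop over $\pone$. Flops of $3$-folds
preserve smoothness \cite{kollar}, so the result is again a block, and the same
reasoning applies to the later steps.

The programme ends with a block $Z'$ on which $H$ is nef and big. By the base
point free theorem $H$ is semiample there. Its section ring is that of $A$, so
it defines a birational morphism $Z' \to Y$. The blocks $Z'$ obtained in this
way are bounded by theorem \ref{birkarthm}.
\end{proof}

\subsection{K\"ahler classes}

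We use two more standard results. The first extends the cone theorem of Sterk
\cite{sterk} to fields that are not algebraically closed.

\begin{thm}[Bright, Logan and van Luijk {\cite[\S 3]{blvl}}]
\label{conethm}
Let $F$ be a K3 surface over a field of characteristic zero. Then $\Aut F$ is
finitely generated, and there is a cone $\Pi \subset (\Pic F)_{\bbr}$, spanned by
finitely many nef line bundles, whose translates under $\Aut F$ cover the ample
cone.
\end{thm}

The second is Shokurov's finiteness of models \cite[Theorem 6.20]{shokurov},
combined with log abundance for $3$-folds \cite{kmm}. We state it for a block
$Z$. Since $K_{Z}$ is trivial over $\pone$, a small multiple $\Delta$ of any
effective divisor gives a klt pair with $K_{Z} + \Delta$ equivalent to $\Delta$
over $\pone$, and the theorem takes the following form.

\begin{thm}
\label{geogthm}
Let $C \subset (\Pic Z)_{\bbr}$ be spanned by $\pm\Sigma$ and finitely many
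effective divisors. Then $C$ is a finite union of cones $C_{i}$, each spanned
by $\pm\Sigma$ and a finite set of integral classes $D$, with the following
property. There is a birational contraction $Z \dashrightarrow Z_{i}$ over
$\pone$ to a normal projective variety, and a common resolution
$p : W \to Z$, $q : W \to Z_{i}$, such that for each of these classes
\begin{equation}
\label{zariskieq}
p^{*}D \equiv q^{*}L_{D} + E_{D} ,
\end{equation}
where $L_{D}$ is a base point free line bundle and $E_{D}$ is effective and
$q$-exceptional.
\end{thm}

Abundance gives semiampleness over $\pone$. We have made $L_{D}$ base point free
by replacing $D$ with a multiple and adding a multiple of $\Sigma$.

\begin{proof}[Proof of theorem \ref{blockthm}]
By proposition \ref{flopprop} it suffices to fix a family of blocks
$\calz \to T$, and to treat the blocks that have a small map to one of its
fibres. By noetherian induction it is enough to do so for the fibres over some
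dense open subset of $T$. We may therefore replace $T$ by any non-empty variety
\'etale over it, which we call \emph{shrinking} $T$.

Let $Z$ be the geometric generic fibre. Its field of definition is abstractly
isomorphic to $\bbc$, so the results above apply to it. Any finite collection of
varieties, maps and divisors over that field spreads out over $T$ after
shrinking. In particular we may assume that the anticanonical fibrations form a
morphism $\calz \to T \times \pone$. Since $H^{1}(\mathcal{O})$ and
$H^{2}(\mathcal{O})$ vanish for blocks, we may also assume that specialisation
identifies $\Pic Z$ with $\Pic \calz_{t}$ for all $t$.

\smallskip
\emph{Step 1: the generic fibre.}
Let $F$ be the generic fibre of $Z \to \pone$, and let $\Pi$ be as in theorem
\ref{conethm}. An automorphism of $F$ is a birational self-map of $Z$ over
$\pone$. It is small, because $Z$ is smooth and $K_{Z}$ is nef over $\pone$
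\cite[Theorem 3.52]{km}. Thus $\Aut F$ acts on $\Pic Z$. Shrink $T$ so that a
finite set of generators, and their inverses, specialise to small birational
self-maps of every $\calz_{t}$ with the same action on $\Pic$. Then the action of
\emph{every} element of $\Aut F$ on $\Pic$ is realised by a small self-map of
every $\calz_{t}$.

The restriction $\Pic Z \to \Pic F$ is onto, and its kernel is spanned by
components of fibres. Modulo $\bbr\Sigma$, the negative of such a component is a
non-negative combination of the other components of the same fibre. Nef line
bundles on $F$ are effective by Riemann-Roch. Hence the preimage $C$ of $\Pi$ in
$(\Pic Z)_{\bbr}$ is spanned by $\pm\Sigma$ and finitely many effective divisors.

Apply theorem \ref{geogthm} to $C$. Shrink $T$ so that the $Z_{i}$ spread out to
projective families $\calz_{i} \to T$ with normal fibres, and so that the
conclusions of that theorem hold on every fibre.

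\smallskip
\emph{Step 2: moving a K\"ahler class into $C$.}
Let $Z'$ be a block with a K\"ahler class $\kappa$, and let
$\psi : Z' \dashrightarrow \calz_{t}$ be small. As $\psi$ is an isomorphism on
the general fibre, $\psi_{*}\kappa$ is ample on the general fibre of
$\calz_{t} \to \pone$. Ampleness is open in families, so the corresponding class
is ample on $F$. After composing $\psi$ with a small self-map of $\calz_{t}$, we
may therefore assume that $\psi_{*}\kappa \in C$. Then for some $i$, and some
subset $J$ of the generators of $C_{i}$,
\[ \psi_{*}\kappa = \sum_{D \in J} a_{D}D + b\Sigma, \qquad a_{D} > 0 . \]
Let $L = \sum a_{D}L_{D}$, a nef class on $\calz_{i,t}$.

\smallskip
\emph{Step 3: identifying the model.}
Take a common resolution $W$ of $Z'$, $\calz_{t}$ and $\calz_{i,t}$, with maps
$p'$, $p$ and $q$ to them. By \eqref{zariskieq},
\[ p'^{*}\kappa + E' \equiv p^{*}\psi_{*}\kappa \equiv
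q^{*}L + b\Sigma + E . \]
Here $E$ is effective and $q$-exceptional, while $E'$ is exceptional for $p$ and
$p'$. Since $\calz_{t} \dashrightarrow \calz_{i,t}$ is a contraction, $E'$ is also
$q$-exceptional. Apply the negativity lemma \cite[Lemma 3.39]{km} twice. The
divisor $E - E'$ is $q$-nef and $q$-exceptional, so $E' \geq E$. The divisor
$E' - E$ is $p'$-nef and $p'_{*}(E - E') \geq 0$, so $E \geq E'$. Therefore
\[ p'^{*}\kappa \equiv q^{*}L + b\Sigma . \]
As $\kappa$ is ample, every curve contracted by $q$ is contracted by $p'$. So
$\calz_{i,t} \dashrightarrow Z'$ is a morphism. It contracts no divisor, since
every divisor on $\calz_{i,t}$ comes from $\calz_{t}$ and $\psi$ is small. A small
birational morphism to a smooth variety is an isomorphism. Thus
$Z' \cong \calz_{i,t}$, with $\kappa = L + b\Sigma$.

The line bundle $\Sigma + \sum_{D \in J} L_{D}$ is base point free. It is
positive on every curve, because $\kappa$ is, so it is ample. For each of the
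finitely many pairs $(i,J)$, consider the constructible set of $t \in T$ for
which $\calz_{i,t}$ is a block and this line bundle is ample. Stratifying it
gives finitely many families of blocks, with cone consisting of $\Sigma$ and the
$L_{D}$ for $D \in J$. These have the required property.
\end{proof}

\subsection{Automorphisms}

\begin{lem}
\label{autlem}
Let $\calz \to T$ be a family of blocks. The triples $(t, \Sigma, \gamma)$, where
$\Sigma$ is a smooth fibre of $\calz_{t} \to \pone$ and $\gamma$ is an
automorphism of $\calz_{t}$ fixing $\Sigma$ pointwise, are parametrised by a
scheme of finite type. The order of $\gamma$ is bounded.
\end{lem}

\begin{proof}
Let $H$ be a line bundle that is very ample on each $\calz_{t}$. By noetherian
induction we may shrink $T$. So we can assume that $\Pic \calz_{t}$ is constant,
and that the components of fibres of $\calz_{t} \to \pone$ have classes in a
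finite set $\{E_{j}\}$ independent of~$t$.

The class $D = \gamma^{*}H - H$ vanishes on $\Sigma$, and hence on every smooth
fibre. It is therefore a combination of the $E_{j}$. Both $H$ and $\gamma^{*}H$
are ample, so the numbers $\gamma^{*}H \cdot H \cdot E_{j}$ and
$H^{2} \cdot E_{j}$ lie between $0$ and
$\gamma^{*}H \cdot H \cdot \Sigma = H^{2} \cdot \Sigma$. Hence the integers
$D \cdot E_{j} \cdot H$ are bounded. By Zariski's lemma on a general surface in
$|H|$, they determine $D$ modulo $\bbq\Sigma$. The multiple of $\Sigma$ is then
determined by $(\gamma^{*}H)^{3} = H^{3}$, since
\[ (H' + c\Sigma)^{3} = H'^{3} + 3c\,H'^{2} \cdot \Sigma . \]
So $\gamma^{*}H$ lies in a finite set. The graphs of the $\gamma$ thus have
bounded degree, which proves the first claim.

For fixed $t$ and $\Sigma$ the $\gamma$ form an algebraic group. Writing
$Z = \calz_{t}$, its Lie algebra is contained in
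$H^{0}(T_{Z}(-\Sigma)) = H^{0}(\Omega^{2}_{Z}) = 0$. So the group is finite, and
its order is bounded because the family has finite type.
\end{proof}

\begin{cor}
\label{halfcor}
There are finitely many admissible families such that every EAC \gtmfd{} with
cross-section $T^{2} \times K3$ is either a folded cylinder, or isomorphic to
$M_{p}$ for a point $p$ of one of their parameter spaces.
\end{cor}

\begin{proof}
By lemma \ref{splitlem}, theorem \ref{hhnthm} and lemma \ref{rclem}, a half that
is not a folded cylinder is determined by data
$(Z, \Sigma, \gamma, \Lambda_{0}, \kappa, \sigma, \zeta, \xi)$ with $Z$ a block.
It is unchanged if we replace $\kappa$ by another K\"ahler class that differs
from it by a multiple of $\Sigma$. By theorem \ref{blockthm} we may therefore
assume that $Z$ belongs to one of finitely many families and that
$\kappa = \sum a_{j}L_{j}$ with all $a_{j} > 0$. By lemma \ref{autlem} the
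possible $(Z, \Sigma, \gamma)$ are parametrised by a scheme of finite type, and
$k$ is bounded. This leaves finitely many choices for $\Lambda_{0}$. The
conditions in definition \ref{admdef} are constructible, so stratifying gives
the families.
\end{proof}

\section{The matching problem}
\label{matchsec}

\subsection{Matchings and cohomology}

Let $X = \bbr^{2}/\Lambda \times \Sigma$ carry the structure \eqref{crosseq}, and
define a linear map
\[ h : \bbr\partial_{t} \oplus \Lambda_{\bbr} \to H^{2}(\Sigma;\bbr), \qquad
\partial_{v} \mapsto [\omega^{I}], \quad \partial_{u} \mapsto [\omega^{J}],
\quad \partial_{t} \mapsto [\omega^{K}] . \]
Its image $P$ is a positive $3$-plane for the intersection form. Let $q$ be the
positive definite form on the real span of the lattice
\[ \Gamma = \Lambda \oplus H^{2}(\Sigma;\bbz) \]
given by the orthogonal sum of the flat metric on $\Lambda_{\bbr}$, the
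intersection form on $P$, and minus the intersection form on $P^{\perp}$.

\begin{defn}
A \emph{lattice matching} between two such cross-sections $X_{\pm}$ is an
isomorphism $\rho = \rho_{T} \oplus \rho_{\Sigma} : \Gamma_{+} \to \Gamma_{-}$,
where $\rho_{T} : \Lambda_{+} \to \Lambda_{-}$ is an orientation-reversing
isometry, $\rho_{\Sigma}$ preserves the intersection forms, and
\[ \rho_{\Sigma}\, h_{+}(c\,\partial_{t} + y) =
h_{-}(-c\,\partial_{t} + \rho_{T}y) \qquad
\textrm{for } c \in \bbr, \; y \in \Lambda_{+} . \]
\end{defn}

Note that a lattice matching takes $q_{+}$ to $q_{-}$.

\begin{lem}
\label{torellilem}
Every matching induces a lattice matching. Every lattice matching is induced by
a matching $r = r_{T} \times r_{\Sigma}$, where $r_{\Sigma}$ is unique and $r_{T}$
is unique up to translation. If the structures on $X_{\pm}$ vary continuously
and a fixed $\rho$ remains a lattice matching, then $r_{\Sigma}$ varies
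continuously.
\end{lem}

\begin{proof}
A matching is an isometry, so it is the product of an affine map of tori and an
isometry of K3 surfaces. Substituting in \eqref{crosseq} gives the first claim.

Given $\rho$, the map $(-1) \oplus \rho_{T}$ is an orientation-preserving
isometry of $\bbr^{3}$. So $\rho_{\Sigma}$ takes the classes of the
hyper-K\"ahler triple on $\Sigma_{+}$ to those of a rotation of the triple on
$\Sigma_{-}$. The Torelli theorem provides a unique $r_{\Sigma}$, and we can take
$r_{T}$ to be any affine map with linear part $\rho_{T}$.

For a convergent sequence of structures, every subsequence of the isometries
$r_{\Sigma}$ has a smoothly convergent subsequence. The limit induces
$\rho_{\Sigma}$, so it is the unique $r_{\Sigma}$ for the limiting structures.
\end{proof}

\subsection{Reduction theory}

\begin{defn}
Let $\Gamma$ be a lattice. A set $\calq$ of positive definite forms on
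$\Gamma_{\bbr}$ is \emph{reduced} if there are a constant $C$ and finitely many
bases of $\Gamma_{\bbq}$, such that every $q \in \calq$ satisfies
\[ |q(e_{i}, e_{j})| \leq C\,q(e_{i}, e_{i}) \textrm{ for all } i, j, \qquad
\prod_{i} q(e_{i}, e_{i}) \leq C \det\big(q(e_{i}, e_{j})\big) \]
in one of these bases.
\end{defn}

Equivalently, $\calq$ lies in a finite union of rational Siegel sets for
$GL(\Gamma_{\bbq})$. Compact sets of forms are reduced, and so are finite unions
of reduced sets. If $\Gamma_{\bbq}$ is a direct sum, then the orthogonal sums of
forms taken from reduced sets on the summands make up a reduced set. The point
of the notion is Siegel's finiteness theorem.

\begin{thm}[see {\cite[\S 4]{borel}}]
\label{siegelthm}
Let $\calq_{\pm}$ be reduced sets of forms for lattices $\Gamma_{\pm}$. Then only
finitely many isomorphisms $\Gamma_{+} \to \Gamma_{-}$ take some member of
$\calq_{+}$ to a member of $\calq_{-}$.
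\end{thm}

We need two sources of reduced sets, one for K\"ahler classes and one for
periods. The first is an elementary case of the relation between polyhedral
cones and Siegel sets. Let $N$ be a lattice of signature $(1,n)$. For
$\kappa \in N_{\bbr}$ with $\kappa^{2} > 0$, define a positive definite form by
\[ q_{\kappa}(x,x') =
\frac{2(x \cdot \kappa)(x' \cdot \kappa)}{\kappa^{2}} - x \cdot x' . \]

\begin{lem}
\label{conelem}
Let $l_{1}, \ldots, l_{m} \in N$ lie in the closure of one component of the
positive cone. Then the forms $q_{\kappa}$, for $\kappa = \sum a_{j}l_{j}$ with
$a_{j} \geq 0$ and $\kappa^{2} > 0$, make up a reduced set.
\end{lem}

\begin{proof}
The form $q_{\kappa}$ depends only on the ray of $\kappa$. Two non-zero,
non-proportional vectors in the closed cone have positive product, so the only
null rays in the cone spanned by the $l_{j}$ are rays of null generators. Away
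from neighbourhoods of these, the $q_{\kappa}$ lie in a compact set.

Let $e$ be a non-zero null generator. Choose a null vector $f \in N_{\bbq}$ with
$e \cdot f = 1$, and let $W$ be the negative definite complement of $e$ and $f$.
Scale $\kappa$ so that $\kappa \cdot e = 1$, and write
$\kappa = \alpha e + f + w$ with $w \in W_{\bbr}$. Then $w$ is a convex
combination of the $W$-components of the vectors $l_{j}/(l_{j} \cdot e)$, for
$l_{j}$ not proportional to $e$. So $w$ is bounded, and
$y = \frac{1}{2}\kappa^{2} = \alpha + \frac{1}{2}w^{2}$ tends to infinity as the
ray of $\kappa$ approaches that of $e$. For $x, x'$ in a fixed rational basis of
$W$,
\begin{gather*}
q_{\kappa}(e,e) = \frac{1}{y}, \qquad
q_{\kappa}(e,x) = \frac{x \cdot w}{y}, \qquad
q_{\kappa}(e,f) = -\frac{w^{2}}{2y}, \\
q_{\kappa}(x,x') = -x \cdot x' + O(1/y), \qquad
q_{\kappa}(x,f) = O(1), \qquad
q_{\kappa}(f,f) = y + O(1) .
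\end{gather*}
The determinant of $q_{\kappa}$ is independent of $\kappa$. Both inequalities in
the definition therefore hold uniformly for large $y$.
\end{proof}

For the second source, \emph{definable} will mean definable in the o-minimal
structure $\bbr_{\mathrm{an,exp}}$ \cite{vddm}. We use only that the definable
sets include the semi-algebraic ones, are closed under products, Boolean
operations and projections, and have finitely many path components \cite{vdd}.

\begin{thm}[Bakker, Klingler and Tsimerman
{\cite[Theorems 1.3 and 1.5, \S 4]{bkt}}]
\label{bktthm}
Consider a polarised integral variation of Hodge structure on a smooth
quasi-projective variety $S$. There are finitely many convex semi-algebraic
sets $U$, with continuous maps $U \to S$ whose images cover $S$, such that in a
flat trivialisation over each $U$ the Hodge filtration is a definable function
and the Hodge forms make up a reduced set.
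\end{thm}

The sets $U$ are products of discs and vertical half-strips, which map onto
punctured polydiscs in a normal crossings compactification of $S$.

\begin{prop}
\label{tameprop}
The parameter space $\calp$ of an admissible family is covered by the images of
finitely many continuous maps $\calu \to \calp$, where $\calu$ is a definable
set, with the following property. The lattices $\Gamma$ of the cross-sections of
the $M_{p}$ can be trivialised over $\calu$ so that $h$ and the flat metric on
$\Lambda$ are definable functions, and the forms $q$ make up a reduced set.
\end{prop}

\begin{proof}
The images $N$ of $H^{2}(\calz_{s};\bbz) \to H^{2}(\Sigma_{s};\bbz)$ form a local
system on $S$. They consist of $(1,1)$-classes and contain ample ones, so $N$
has signature $(1,n)$ by the Hodge index theorem. The orthogonal complements
$N^{\perp}$ form a polarised variation of Hodge structure, containing
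$H^{2,0}(\Sigma_{s})$.

Apply theorem \ref{bktthm} to $N^{\perp}$, and let
$\calu = U \times_{S} \calp$. Trivialise $H^{2}(\Sigma_{s};\bbz)$ over $U$, and
identify $\Lambda$ with $\Lambda_{0}$. The classes $l_{j} = L_{j}|_{\Sigma}$ are
then constant. So $\calu$ is the set of $(x, a, \sigma, \zeta, \xi)$ with
$x \in U$ and $\sigma$ in the line $H^{2,0}$ determined by $x$, subject to
semi-algebraic conditions, and it is definable. The flat metric is
$\mathrm{diag}(\zeta^{2}, \xi^{2})$ in the standard basis of
$\Lambda_{0} \otimes \bbq$. The map $h$ is given by $\zeta$, $\xi$,
$\kappa|_{\Sigma} = \sum a_{j}l_{j}$ and $\sigma$. Both are definable.

The plane $P$ is spanned by $\kappa|_{\Sigma} \in N_{\bbr}$ and by the real and
imaginary parts of $\sigma$, which lie in $N^{\perp}_{\bbr}$. Hence the
decomposition
\[ \Gamma_{\bbq} = \Lambda_{\bbq} \oplus N_{\bbq} \oplus N^{\perp}_{\bbq} \]
is orthogonal for $q$. On the first summand $q$ is diagonal in a fixed basis, so
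these forms make up a reduced set. On the second it is $q_{\kappa}$, and lemma
\ref{conelem} applies because the $l_{j}$ are nef. On the third it is the Hodge
form, to which theorem \ref{bktthm} applies.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of theorem \ref{mainthm}]
Corollary \ref{halfcor} and proposition \ref{tameprop} provide a finite
collection of definable sets $\calu$, whose points give all halves with
cross-section $T^{2} \times K3$ other than folded cylinders.

Consider first the matching pairs in which neither half is a folded cylinder.
For two members $\calu_{\pm}$ of the collection and an isomorphism
$\rho : \Gamma_{+} \to \Gamma_{-}$ of their lattices, let
\[ \calc(\calu_{+}, \calu_{-}, \rho) =
\{ (p_{+}, p_{-}) \in \calu_{+} \times \calu_{-} :
\rho \textrm{ is a lattice matching at } (p_{+}, p_{-}) \} . \]
A lattice matching takes $q_{+}$ to $q_{-}$, and these forms range over reduced
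sets. By theorem \ref{siegelthm}, $\calc(\calu_{+}, \calu_{-}, \rho)$ is
therefore empty for all but finitely many $\rho$. For fixed $\rho$ it is defined
by algebraic conditions on the maps $h_{\pm}$ and the flat metrics. So it is
definable, and has finitely many path components. Altogether we obtain a finite
number of components.

By lemma \ref{torellilem}, each matching pair determines a point of one of
these components. Suppose that two matching pairs give points of the same
component, and join those points by a path. Along the path the halves vary
continuously by proposition \ref{contprop}. By lemma \ref{torellilem} there are
continuously varying matchings inducing $\rho$. At the end points they agree
with the given matchings up to translations of the torus, which can be deformed
to the identity through translations. So the two matching pairs are deformation
equivalent.

If both halves are folded cylinders, then the glued manifold has a double cover
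that fibres over a circle, and its fundamental group is infinite. It remains to
treat pairs in which exactly one half, say $M_{-}$, is a folded cylinder. Such a
pair amounts to $M_{+}$ together with a free involution $\iota$ of $X_{+}$ that
is a matching of $M_{+}$ with itself. It thus determines a point of one of the
finitely many non-empty definable sets
\[ \{ p \in \calu : (p,p) \in \calc(\calu, \calu, \rho) \}, \qquad
\rho^{2} = 1 , \]
together with the translation part $c \in (\Lambda_{0} \otimes \bbr)/\Lambda_{0}$
of $\iota$. The condition $\iota^{2} = 1$ says that $c$ lies in the closed
subgroup where $\rho_{T}c + c = 0$, which has finitely many components. So the
pairs $(p,c)$ lie in finitely many path components. A path in one of them gives
a continuous family of involutions of $X_{+}$. Nearby actions of a finite group
on a compact manifold are conjugate, by diffeomorphisms that can be chosen to
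depend continuously on the action. Hence all these involutions are free if one
is, and they define a continuous path of matching pairs.
\end{proof}

\section{Boundary points of the moduli space}
\label{bdrysec}

In \cite[\S 5]{jn2} the moduli space of a glued manifold is enlarged by adding a
limit point as $L \to \infty$ for each class of matching pairs. Call such a
boundary point \emph{of K3 type} if the cross-section is $T^{2} \times K3$.
Theorem \ref{mainthm} has the following consequences, in which all ways of
splitting $M$ into two halves are taken into account.

\begin{cor}
Among the compact $7$-manifolds $M$ with finite fundamental group, only
finitely many diffeomorphism types have a moduli space with boundary points of
K3 type. For each of them, these boundary points form finitely many path
components up to diffeomorphisms of $M$.
\end{cor}

\begin{cor}
Any deformation invariant of compact \gtmfd s takes only finitely many values
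on twisted and extra-twisted connected sums with holonomy $G_{2}$. In particular
there are universal bounds for their Betti numbers, the orders of their
fundamental groups and of the torsion in their cohomology, the divisibility of
$p_{1}$, and the invariant $\bar\nu$ of \cite{cgn}.
\end{cor}

Theorem \ref{blockthm} and the proof of proposition \ref{contprop} also show
that the simply connected EAC Calabi-Yau $3$-folds with cross-section
$S^{1} \times K3$ fall into finitely many deformation families.

\begin{rmk}
The proof gives no explicit value for any of these bounds. It also leaves open
the finiteness question for compact \gtmfd s in general, and for gluing along
other cross-sections. When the cross-section is simply connected the halves can
have holonomy $G_{2}$ \cite{kn}, and no description of them by algebraic data is
known. What the theorem does show is that, if there are infinitely many
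deformation families, then all but finitely many of them cannot be obtained by
gluing along $T^{2} \times K3$.
\end{rmk}

\end{document}
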